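# Critical velocity and two-bounce escape of the double sine-Gordon kinks at large $R$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider kink-antikink collisions in the double sine-Gordon model when the parameter $R$ is large. At initial velocities $v_{\rm in}=w/\cosh R$, the field converges to a mechanical system of four subkinks with no free parameter. The convergence persists through the moments at which the subkinks overlap. The limiting collision is inelastic for every $w$, and all the lost energy goes into the vibrational mode. As a consequence, the critical velocity is exactly of order $e^{-R}$, with upper and lower constants fixed by the mechanical system. Below the critical value we find an infinite sequence of scaled velocities at which the kinks escape after two collisions and recover their initial speed in the limit. No numerical simulation is used.

## 1 Introduction

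Kinks of $(1+1)$-dimensional scalar models are the simplest topological defects [1], but their collisions are complicated. A fast kink and antikink separate after one impact, whereas a slow pair is captured. Below the critical velocity $v_{\rm cr}$ there are escape windows, attributed to energy exchange with a vibrational mode [2,3].

For the double sine-Gordon (DSG) model this picture was found by Campbell, Peyrard and Sodano [4]. Gani *et al.* [5] computed $v_{\rm cr}(R)$ numerically and discovered a series of local maxima. They suggested that at large $R$ the collision reduces to pairwise interactions of four sine-Gordon subkinks. Collisions of such composite kinks were simulated further in [6,7].

Among the analytical tools are perturbation theory around the sine-Gordon model [8] and collective coordinates. The collective coordinate models of [9] reproduce $v_{\rm cr}(R)$ well for $R\lesssim2$, that is, before the kink splits. The same work reports no bounce windows at larger $R$. Integrability suggests that $v_{\rm cr}\to0$ as $R\to\infty$ [5,7], but we know of no proof and of no controlled derivation of the rate.

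There are also rigorous results. Well separated slow kinks obey Toda-type equations [10,11], the sine-Gordon two-solitons are stable [12], and the slow repulsive collision of two $\varphi^6$ kinks has been described [13]. These works do not follow a kink and an antikink of a non-integrable model through their overlap.

In this paper we do so for the DSG model. We prove that
$$
w_--\delta\le v_{\rm cr}\cosh R\le w_++\delta,\qquad 0<w_-\le w_+<\infty. \tag{1}
$$
Here $\delta>0$ is arbitrary, the initial half-separation is $\xi=2R+L$ with $L\ge L_0(\delta)$, and $R\ge R_0(L,\delta)$. The numbers $w_\pm$ are thresholds of the system (5) below. We also prove that two-bounce escape occurs at all sufficiently large $R$.

Section 2 introduces the model and the mechanical system. In section 3 we derive this system from the field equation. Section 4 analyses the collision and contains the main results. We conclude in section 5.

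## 2 The double sine-Gordon model at large $R$

### 2.1 Kinks and subkinks

The potential is $V=\tanh^2R\,(1-\cos\phi)+4(1+\cos\frac\phi2)/\cosh^2R$. With $u=\phi+2\pi$ and $\varepsilon=1/\cosh R$, the equation of motion becomes
$$
u_{tt}-u_{xx}+\sin u=-\varepsilon^2\frac{dU}{du},\qquad U=2\left(1-\cos\frac u2\right)^2. \tag{2}
$$
The values $u\in4\pi\mathbb Z$ are true vacua. The odd multiples of $2\pi$ are false vacua with energy density $8\varepsilon^2$.

The kink is $\phi_{\rm k}(x)=K(x+R)+K(x-R)-2\pi$, where $K=4\arctan e^x$ is a subkink. As in [5], the initial data are taken from
$$
u=\phi_{\rm k}\!\left(\frac{x+\xi-v_{\rm in}t}{\sqrt{1-v_{\rm in}^2}}\right)-\phi_{\rm k}\!\left(\frac{x-\xi+v_{\rm in}t}{\sqrt{1-v_{\rm in}^2}}\right),\qquad v_{\rm in}=\varepsilon w,\quad \xi=2R+L. \tag{3}
$$

We say that the kinks *escape* at the first moment when $|u|=\pi$ at the point $x=\xi+R+1$, just outside their starting position. The number of collisions is read from $u(0,t)$, which starts near $4\pi$.

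- The escape occurs *after one collision* if by then $u(0,t)$ has fallen below $-3\pi$ and has not subsequently exceeded $-\pi$.
- It occurs *after two collisions* if $u(0,t)$ has fallen below $-3\pi$, has then exceeded $3\pi$, and has stayed above $\pi$ since.

We define $v_{\rm cr}$ as the infimum of the velocities that give escape after one collision.

### 2.2 The four-subkink system

Consider subkinks with signs $\sigma_j=\pm1$ at the points $x_1<\dots<x_4$. The field is even, so $x_1=-x_4$ and $x_2=-x_3$. Let $\varepsilon Q$ and $\varepsilon P$ be the velocities of $x_3$ and $x_4$, and put
$$
A=\frac{4\sigma_3\sigma_4}{\varepsilon^2}e^{-(x_4-x_3)},\qquad b=\frac4{\varepsilon^2}e^{-2x_3}. \tag{4}
$$
A prime denotes the derivative with respect to $\tau=\varepsilon t$. The limiting equations are
$$
P'=A-1,\quad Q'=1-A-b,\quad A'=(Q-P)A,\quad b'=-2Qb. \tag{5}
$$
They conserve
$$
H=P^2+Q^2+2A-2\ln|A|-b.
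$$
The data (3) correspond to $A=1$, $b=e^{-2L}$ and $P=Q=-w$. We also use
$$
S=P+Q,\quad D=P-Q,\quad a=-A,\quad h=\frac1{|A|\sqrt b},\quad m=\frac1{|A|b}.
$$
These satisfy $S'=-b$, $h'=Ph$ and $m'=Sm$. Note that $x_4=3R+\ln h+o(1)$.

Solutions of (5) blow up when opposite subkinks meet. We call such an event an *encounter* and continue the solution through it as follows.

In an *inner encounter*, $b\to\infty$ while $P$ and $\ln h$ stay finite. With $\zeta=hA$,
$$
\zeta'^2=1+\zeta^2\left(H-P^2-2A+2\ln|A|\right),\quad P'=\zeta/h-1,\quad h'=Ph. \tag{6}
$$
In an *outer encounter*, $a\to\infty$ while $S$ and $\ln m$ stay finite. With $\zeta^2=1/a$,
$$
\zeta'^2=1+\zeta^2\left(\frac H2-\frac{S^2}4-\ln\zeta^2+\frac{\zeta^2}{2m}\right),\quad S'=-\frac{\zeta^2}m,\quad m'=Sm. \tag{7}
$$
Both systems are $C^1$ near $\zeta=0$. We let $\zeta$ cross zero and reverse the signs of the subkinks that meet. The continued orbits depend continuously on their data, and time reversal remains a symmetry.

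## 3 Reduction of the field equation

When the subkinks are separated, we write $K_j=K(x-x_j)$ and
$$
u=u_0+g,\qquad u_0=\sum_j\sigma_jK_j,\qquad u_t=-\sum_j\sigma_jv_j\partial_xK_j+g_1. \tag{8}
$$
Here $g$ and $g_1$ are orthogonal to all $\partial_xK_j$. Let $N$ be the norm of $\mathbf g=(g,g_1)$ in $H^1\times L^2$. The data (3) have $N=O(\varepsilon^2)$. In this section we prove the following statement.

*Consider an orbit of (5) on a finite interval of $\tau$, with finitely many encounters. Suppose that the initial parameters of the field tend to its initial point, and that initially $N=o(\varepsilon)$. Then, uniformly away from the encounters, the parameters converge to the orbit and $N=o(\varepsilon)$. Near an encounter the field is within $\varepsilon$ of a sum of sine-Gordon solutions, eq. (15).*

### 3.1 Separated subkinks

Assume that $P$, $Q$, $\ln|A|$ and $\ln b$ are bounded, and that $N\le\varepsilon$. All gaps are then $2R+O(1)$. The residual $\mathcal R=\partial_x^2u_0-\sin u_0-\varepsilon^2U_u(u_0)$ is $O(\varepsilon^2)$ in $L^2$.

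The force on the $j$th subkink is $f_j=-\int\mathcal R\,\sigma_j\partial_xK_j\,dx$. A neighbour at distance $d$ contributes a force of magnitude
$$
16e^{-d}\int e^x\,{\rm sech}^3x\,dx=32e^{-d},
$$
which is repulsive for equal signs [1]. The term with $U$ contributes $8\varepsilon^2$, directed towards the false vacuum. The corrections are $o(\varepsilon^2)$. The subkink mass is 8, so these are the forces in (5).

Expanding the conserved energy in the same way gives
$$
E=E_0(\varepsilon)+8\varepsilon^2H+\frac12\int\left(g_1^2+g_x^2+g^2\cos u_0\right)dx+o(\varepsilon^2). \tag{9}
$$
The integral is comparable to $N^2$, because the zero modes have been removed.

To show that $\mathbf g$ exerts no force, we use the corrected momenta of [10,11]. Let $\chi_j$ be a cutoff around $x_j$ that varies only in the middle thirds of the gaps, with $\partial_x\chi_j=O(1/R)$. Put
$$
\pi_j=-\int u_t\,(\sigma_j\partial_xK_j+\chi_jg_x)\,dx=8v_j+O(\varepsilon^2).
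$$
We differentiate this using (2).

- The terms linear in $g$ are $o(\varepsilon^2)$, since $\partial_xK_j$ is a zero mode.
- The two terms containing $\dot x_j\int u_t\,\partial_x^2K_j\,dx$ cancel.
- The term $\frac12\int g^2\sin u_0\,\sigma_j\partial_xK_j\,dx$ cancels against $-\int\chi_jg\,g_x\cos u_0\,dx$ after integration by parts.
- The remaining quadratic terms contain $\partial_x\chi_j$, and are $O(\varepsilon^2/R)$.

Hence $\dot\pi_j=f_j+o(\varepsilon^2)$. The orthogonality conditions give $\dot x_j=v_j+O(\varepsilon^2)$. By Gronwall's inequality the parameters follow (5) up to $o(1)$. In particular $H$ changes by $o(1)$, and (9) yields
$$
N(t)\le C\,N(t_0)+o(\varepsilon) \tag{10}
$$
with an absolute constant $C$. This preserves the assumption $N\le\varepsilon$ whenever $N(t_0)/\varepsilon$ is small.

### 3.2 Small perturbations of a meeting pair

Two slow opposite subkinks meet along the threshold solution of the sine-Gordon equation,
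$$
B(t,x)=4\arctan\frac t{\cosh x}=K(x+x_0)-K(x-x_0),\qquad t=\sinh x_0 .
$$
We must control perturbations of $B$ for times of order $1/\varepsilon$. For this we map them to free waves, in the spirit of the Bäcklund method [12,14].

Put $\Box=\partial_t^2-\partial_x^2$, $\Delta=\cosh^2x+t^2$ and $c=\cos(B/2)=(\cosh^2x-t^2)/\Delta$. Define
$$
T_2=\partial_x^2+\frac{\Delta_x}\Delta\partial_x+\frac{\Delta_t}\Delta\partial_t+1+c-c^2 .
$$
Then
$$
(\Box+\cos B)g=0\quad\Longrightarrow\quad(\Box+1)T_2g=0. \tag{11}
$$
To check this, eliminate $g_{tt}$ and use
$$
\Box\ln\Delta=c^2-1,\qquad c_t=-(1+c)\frac{\Delta_t}\Delta,\qquad c_x=(1-c)\frac{\Delta_x}\Delta .
$$
The coefficients of $g_{xx}$, $g_{xt}$, $g_x$ and $g_t$ cancel. The coefficient of $g$ then vanishes as well, because $T_2$ annihilates the positive solution $B_t=4\cosh x/\Delta$. For a single subkink the same role is played by $T_1=\partial_x+\tanh x$.

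We let $T_n$ act on Cauchy data by $(g,g_t)\mapsto(T_ng,\partial_tT_ng)$. It is an elliptic system of ordinary differential operators, and it tends to the invertible operators $(\partial_x\pm1)^n$ as $x\to\pm\infty$. It is therefore a Fredholm operator from $H^1\times L^2$ to $H^{1-n}\times H^{-n}$.

Let $\delta E$ and $\delta\Pi$ be the first variations of the sine-Gordon energy and momentum. At $t=0$ the kernel of $T_2$ is spanned by
$$
{\rm sech}\,x\cdot(1,0),\quad {\rm sech}\,x\cdot(0,\tanh x),\quad {\rm sech}\,x\cdot(x,0),\quad {\rm sech}\,x\cdot(0,x\tanh x-1).
$$
The first two vectors are the shifts of $B$ in $t$ and $x$. On the last two, $(\delta\Pi,\delta E)$ equals $(-4,0)$ and $(0,-4)$. The linearized flow transports the kernel and conserves $\delta\Pi$ and $\delta E$. Thus, for $\mathbf g$ orthogonal to the two shifts in $L^2\times L^2$,
$$
\|\mathbf g\|\lesssim\|T_2\mathbf g\|+|\delta\Pi|+\langle t\rangle|\delta E|,\qquad \langle t\rangle=\sqrt{1+t^2}. \tag{12}
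$$
The same bound, without $\delta E$, holds for $T_1$.

The constant in (12) is uniform in $t$. Indeed, as $|t|\to\infty$, the operator $T_2$ tends to $(\partial_x\pm1)T_1$ near the two subkinks. The normalized shifts, together with $\delta\Pi$ and $\langle t\rangle\delta E$, tend to the sums and differences of the corresponding single-subkink quantities. A partition of unity varying on the scale $|x_0|$ has commutators $O(1/|x_0|)$ with $T_2$. It therefore reduces (12) to the bound for $T_1$.

During an encounter the four subkinks form groups, labelled by $\alpha$. In an inner encounter the groups are a subkink, a pair and a subkink. In an outer encounter they are two pairs. If group $\alpha$ has $k_\alpha$ subkinks on its left and $l_\alpha$ on its right, put
$$
T^{(\alpha)}=(\partial_x+1)^{k_\alpha}(\partial_x-1)^{l_\alpha}T_{n_\alpha},
$$
where $n_\alpha$ is its size and $T_{n_\alpha}$ is centred on it. Adjacent operators have a common constant limit in the gap between their groups. We define
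$$
T=\sum_\alpha T^{(\alpha)}-\sum_{\rm gaps}(\text{common limit}). \tag{13}
$$
It maps $H^1\times L^2$ to $H^{-3}\times H^{-4}$, where the free Klein-Gordon flow is an isometry.

If $u_\alpha$ is the field of group $\alpha$, the error of $T$ in the intertwining relation consists of the terms
$$
(T-T^{(\alpha)})\big(0,(1-\cos u_\alpha)g\big). \tag{14}
$$
They contain products of tails of different groups. When the groups are at least $2R$ apart, they are $O(\varepsilon^2\|\mathbf g\|)$. The same partition of unity extends (12) to $T$, with one set of constraints for each group.

### 3.3 Passage through an encounter

Fix a small $\eta>0$, put $\eta_1=\eta|\ln\eta|$, and start a slow time $\eta$ before the encounter. The constants below do not depend on $\eta$.

Give each group its current mean velocity $v_\alpha=O(\varepsilon)$, with Lorentz factor $\gamma_\alpha$, and keep this velocity fixed. Up to a sign and a multiple of $2\pi$, its field is
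$$
u_\alpha=K(\gamma_\alpha(x-X_\alpha))\quad\text{or}\quad u_\alpha=B\big(s-\gamma_\alpha v_\alpha(x-X_\alpha),\,\gamma_\alpha(x-X_\alpha)\big).
$$
These solve the sine-Gordon equation when $\dot X_\alpha=v_\alpha$ and $\dot s=1/\gamma_\alpha$. Let $\mathbf u_\alpha$ be their Cauchy data. We decompose
$$
(u,u_t)=\sum_\alpha\mathbf u_\alpha+\mathbf g, \tag{15}
$$
choosing $X_\alpha(t)$ and $s(t)$ so that $\mathbf g$ is orthogonal to $\partial_X\mathbf u_\alpha$ and $\partial_s\mathbf u_\alpha$.

Initially $\varepsilon|s|\simeq|\zeta|\simeq\eta$. By (6) and (7), $|\zeta'|=1+O(\eta\eta_1)$. The relative velocity of the pair thus differs from that in $B$ by $O(\varepsilon\eta_1)$, so initially $N\lesssim\varepsilon\eta_1$.

We follow the solution while $N\le\varepsilon$, until $s$ reaches the opposite of its initial value. Equation (2) gives the linearized equation for $\mathbf g$, plus modulation terms, plus a source of norm $O(\varepsilon^2)$. Since $\|\partial_s\mathbf u_\alpha\|$ is of order $1/\langle s\rangle$, the orthogonality conditions give
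$$
|\dot X_\alpha-v_\alpha|+\frac{|\dot s-1|}{\langle s\rangle}\lesssim\varepsilon .
$$
Hence the passage lasts $O(\eta/\varepsilon)$. The groups move by $O(\eta)$ and remain more than $2R$ apart. We now estimate the three terms in (12).

1. The $s$-derivatives of the coefficients of $T$ are $O(1/\langle s\rangle)$. Also, $T$ annihilates the normalized shifts up to $O(\varepsilon)$. Modulation, boosts and (14) therefore contribute a source $O(\varepsilon^2)$ to the free equation for $T\mathbf g$. Hence $\|T\mathbf g\|\lesssim\varepsilon\eta_1$.

2. The momentum flux, averaged over a unit interval midway between groups, is $O(\varepsilon^2)$. The momentum of $\mathbf u_\alpha$ is constant. Hence $|\delta\Pi_\alpha|\lesssim\varepsilon\eta_1$.

3. The sine-Gordon energy of $\mathbf u_\alpha$ is constant. The interaction between groups, the terms quadratic in $\mathbf g$, and $\delta E$ of a single subkink are all $O(\varepsilon^2)$. The length of false vacuum changes by $O(1+|\ln(\varepsilon\langle s\rangle)|)$. If there are two pairs, they have equal $\delta E$ by symmetry. Conservation of energy then gives
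$$
\langle s\rangle|\delta E_\alpha|\lesssim\varepsilon^2\langle s\rangle\,|\ln(\varepsilon\langle s\rangle)|\lesssim\varepsilon\eta_1 .
$$

Thus $N\lesssim\varepsilon\eta_1$ throughout, which justifies the assumption $N\le\varepsilon$.

At the exit the field again has the form (8), with the sign of $\zeta$ reversed. The variables $(P,h)$, or $(S,m)$, have changed by $O(\eta_1)$. By (9), so has $H$. The orbit of (6) or (7) has the same properties.

By continuous dependence and (10), the later errors in the parameters and in $N/\varepsilon$ are $O(\eta_1)+o(1)$. We let $\varepsilon\to0$ and then $\eta\to0$. Repeating the argument at each encounter proves the statement.

## 4 Collisions of the kinks at large $R$

Call an orbit *incoming*, with speed $w\ge0$, if $(A,b,P,Q)\to(1,0,-w,-w)$ as $\tau\to-\infty$. Such an orbit has $H=2+2w^2$.

We show first that every incoming orbit undergoes an inner, an outer and an inner encounter, in this order. We also show that the value $S_2$ of $S$ at the outer encounter is positive. This sign will force the collision to be inelastic.

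It is convenient to use
$$
p=-P,\qquad r=1-A=p',\qquad Z=p^2-r-w^2 .
$$
Equations (5) and the value of $H$ give
$$
Z'=2p+AS,\qquad r'=2pr-Z',\qquad Z''+2AZ=2G, \tag{16}
$$
where $G(r)=r+(1-r)\ln|1-r|$. Both $Z$ and $Z'$ are continuous at an inner encounter.

For $A>0$ we also use $\rho=-\ln A$ and the vibrational energy $I=\frac12D^2+2(A-1-\ln A)$. They satisfy
$$
\rho'=D,\qquad D'=b-2r,\qquad I'=bD,\qquad H=2+I+\tfrac12S^2-b. \tag{17}
$$
In particular, $\sqrt{2I}$ changes by no more than $S$ does.

### 4.1 Approach of the kinks

Take the data $A=1$, $P=Q=-w$, $b=b_0$, or an incoming orbit, for which we put $b_0=0$. Let $j=-S-2w\ge0$. Then $\sqrt{2I}\le j$, so $P\le0$, and
$$
j'=b=b_0+I+2wj+\tfrac12j^2 .
$$
Normalize the time so that $j$ has a small fixed value at $\tau=0$. The states at $\tau=0$ then lie in a compact set. Every limit of these orbits with $b_0\to0$ and $w\to w_0$ is incoming with speed $w_0$.

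For $w>0$ the incoming orbit is the branch $b>0$ of a one-dimensional unstable manifold. It is unique, and it is a power series in $e^{2w\tau}$. Equations (16) and (17) give $r\simeq b/(2+4w^2)$ and $Z\simeq r^2/(2+16w^2)$.

For $w=0$, $j$ is of order $1/|\tau|$. The identity $(I-b\rho)'=-b'\rho$ gives $\rho,D=O(\tau^{-2})$, and hence $b\simeq2/\tau^2$. A decaying solution of $f''+2f=O(|\tau|^{-k})$, $k>1$, satisfies $f,f'=O(|\tau|^{1-k})$. We apply this to $\rho-b/2$, then to $D-b'/2$, and then three times to $Z-G$. The result is
$$
r\simeq\tau^{-2},\qquad r'\simeq2|\tau|^{-3},\qquad Z\simeq r^2/2,\qquad Z'=O(|\tau|^{-5}).
$$

In both cases $r'>0$ and $Z>0$ at early times, $Z=O(r^2)$, and $dZ/dr\to0$.

### 4.2 The first encounter

While $r<1$ and $r'>0$, the function $Z$ stays positive. Indeed, $\frac12Z'^2+AZ^2-2GZ$ starts from zero and has derivative $-r'Z(Z-2\ln A)<0$. It is thus negative, which excludes $Z=0$.

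Next we bound $dZ/dr$. From (16),
$$
(2pZ'-Z^2-2rZ)'=4p(G-Z),\qquad 2p\,d\tau=\frac{dr+dZ}r .
$$
Put
$$
\Gamma(r)=\int_0^r\frac{G(q)}q\,dq=\sum_{n\ge2}\frac{r^n}{n^2(n-1)},\qquad k_\lambda(q)=(1-\lambda)r+\frac{G(q)}q+\ln\frac qr .
$$
Integration by parts gives, for any $\lambda$,
$$
pZ'-\lambda rZ=\Gamma(r)+\int_0^rk_\lambda\,dZ-\frac{1-r}{2r}Z^2-\int_0^r\frac{Z^2}{2q^2}\,dq. \tag{18}
$$
The function $k_\lambda$ is increasing. If $q_0$ is its zero, then $\int_0^{q_0}k_\lambda\,dZ=-\int_0^{q_0}Z\,dk_\lambda\le0$. So, as long as $dZ/dr\le\nu$,
$$
pZ'-\lambda rZ\le\Gamma(r)+\nu\int_{q_0}^rk_\lambda\,dq. \tag{19}
$$

Choose $\lambda=2\nu/(1+\nu)$. If the right-hand side of (19) is less than $\lambda r^2$, then $Z'<\lambda pr$, because $p^2\ge r+Z$. This means that $r'>0$ and $dZ/dr<\nu$, so the assumed bound persists.

The right-hand side divided by $r^2$ increases with $r$, as the substitution $q\to rq$ shows. It is enough to check the end of each range:

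| $r$ | $\nu$ | $q_0$ | $\Gamma(r)$ | $\int_{q_0}^rk_\lambda\,dq$ | right side of (19) | $\lambda r^2$ |
|---|---|---|---|---|---|---|
| $3/4$ | $0.25$ | $0.383$ | $0.17496$ | $0.19015$ | $0.2225$ | $0.2250$ |
| $1$ | $0.32$ | $0.455$ | $0.35507$ | $0.39097$ | $0.4802$ | $0.4848$ |

The integrals are evaluated with the primitive $\Gamma(q)+q\ln(q/r)+[(1-\lambda)r-1]q$.

Thus $dZ/dr<0.25$ for $r\le3/4$, and $dZ/dr<0.32$ for $r\le1$. The value $r=1$ is reached in finite time, and this is an inner encounter.

At that moment (18) with $\lambda=0$, for which $q_0=0.309$, gives
$$
pZ'\le0.3551+0.25\cdot0.2964+0.32\cdot0.3959<0.556 .
$$
Also, $1/h=r'>2p/1.32$.

Finally, $Z'>0$ at this encounter. For $r\ge1/3$ we have $G>0.27\,r(1-r)\ge AZ$, so $Z''>0$. If $Z'\le0$ at $r=1$, it follows that $Z\le\min(r/4,1/12)$ throughout. But (18) can be rewritten as
$$
pZ'=\Gamma(1)+2Z-\int_0^1\left(Z\,|\ln(1-q)|+\tfrac12Z^2\right)\frac{dq}{q^2},
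$$
and the integral would be less than $0.27<\Gamma(1)$. This is a contradiction.

In summary, at the first encounter
$$
0\le Z<0.27,\qquad 0<pZ'<0.556,\qquad h^2<\frac{0.436}{1+w^2}. \tag{20}
$$

### 4.3 The second encounter

Now $a>0$. Put $y=\ln a-Z$ and $\mu=aS=2p-Z'$. Then
$$
y'=rS,\qquad Z''=2r-2ay,\qquad a'=2pa+\mu,\qquad b=S^2+2pS-2y. \tag{21}
$$
Introduce also
$$
z=e^Z,\quad \theta=e^y=a/z,\quad \hat p=\sqrt{r+Z}\le p,\quad Y=0.44+0.7\,\theta .
$$
We claim that, as long as $y<0$,
$$
\mu\ge2\hat p-Z'>(1-\theta)(z+Y). \tag{22}
$$

At $a=0$ this follows from (20). Indeed, $2\sqrt{1+Z}-0.556/\sqrt{1+Z}-e^Z$ is concave, and it exceeds $0.44$ at $Z=0$ and at $Z=0.27$. While $y<0$ we have $Z''>0$, so $z\ge1$.

Suppose that the second inequality in (22) becomes an equality. At fixed $Z$ and $Z'$, the difference of its two sides increases with $a$. Replacing $p$ by $\hat p$ in $a'=2pr-Z'$ therefore only lowers the derivative of this difference. The derivative is then at least $z(1-\theta)\,\mathcal C$, where
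$$
\mathcal C=\left(1+\frac Yz\right)\left[z+1+Y_1\left(\theta+\frac1z\right)\right]-2\hat p+\frac{2\theta\ln\theta}{1-\theta},\qquad Y_1=1.4\,\theta-0.26 .
$$

To show that $\mathcal C>0$ we use four elementary inequalities, valid for $z\ge1$ and $0<\theta<1$:
$$
2\hat p\le1+\theta+\frac{1+\theta z+\ln z}{1+\theta},\qquad \ln z\le\frac z3-\frac2{3z}+0.36,
$$
$$
-\ln\theta\le\frac{(1-\theta)(\theta+0.2165)}\theta,\qquad \frac{YY_1}{z^2}\ge\frac{YY_1}z-0.35\,\theta^2 .
$$
The first is the inequality of the means. In the second and third, the difference of the two sides has its only local minimum at $z=2$ and at $\theta=0.317$ respectively, and is positive there. The fourth follows from $YY_1\le1.4\,\theta^2$.

Together they give $(1+\theta)\,\mathcal C\ge\frac23z+B_1/z-B_0$, where
$$
B_0=1.353+2.553\,\theta+1.51\,\theta^2-1.05\,\theta^3,
$$
$$
B_1=\tfrac23+(1+\theta)(Y+Y_1)+(1+\theta)^2YY_1 .
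$$
Expanding, we find
$$
\tfrac83B_1-B_0^2\ge0.12-0.29\,\theta-0.39\,\theta^2+1.5\,\theta^3+5.6\,\theta^4>0 .
$$
For $\theta\le1/4$ the first three terms already have a positive sum. For $\theta\ge1/4$ the polynomial is at least $0.12-0.29\,\theta+0.335\,\theta^2$, which has no real zeros. Hence $\mathcal C>0$, and (22) is proved.

So $S>0$ while $y<0$. Once $y\ge0$, $S$ cannot vanish either, because (21) would give $b\le0$. Therefore $Q>0$, $b$ decreases and $m$ increases. Since $a'\ge2pa$ and $p'\ge a$, the variable $a$ blows up. This is an outer encounter, with $S_2\ge0$.

Suppose that $S_2=0$. Note that $dy/dp=S$ and $dS/dp=-b/r$. The quantity $pS-y=(b-S^2)/2$ decreases to zero, so $y/p$ increases. Its limit is $S_2=0$, and hence $y<0$ throughout.

Then (22) gives $d\ln(1-\theta)/dp\le-1$, so $y$ is exponentially small in $p$. On the other hand, $Z>0$ gives $a<r<p^2$. Therefore $d^2y/dp^2=-1/(mar)\le-{\rm const}/p^4$, and $|y|\ge{\rm const}/p^2$. This contradiction proves that
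$$
S_2>0\quad\text{for all } w\ge0. \tag{23}
$$

### 4.4 The third encounter

We need bounds on the values $S_7$ and $m_7$ of $S$ and $m$ at the moment $a=7$, before the outer encounter.

Up to that moment $Z'>0$. Indeed, $Z''\ge2G$, and $G>0$ for $a<a_0=3.591$. While $Z'\ge0$ we have $2pa\le a'\le2pr$, and $p$ increases. So for $a_0\le a\le7$,
$$
p(a_0)\,Z'\ge\int_0^{a_0}\frac G{1+a}\,da+\int_{a_0}^7\frac Ga\,da>2.33-1.55>0 .
$$

At $a=7$, either $Z\le\ln7$, or (22) gives $e^Z-7<2\sqrt{8+Z}$. In both cases $Z<2.7$. Moreover $(rh^2)'=-h^2Z'<0$ and $m=ah^2$. With (20) we obtain
$$
S_7<S_*:=\tfrac27\sqrt{w^2+10.7},\qquad m_7<\frac{0.382}{1+w^2}. \tag{24}
$$

Put $\kappa^2=1+w^2-S_*^2/4>0.78$. The energy relation reads
$$
\tfrac14D^2=1+w^2+a+\ln a+\tfrac12b-\tfrac14S^2. \tag{25}
$$
Just after the outer encounter $D>0$. While this holds, both $a$ and $\frac12S^2-b$ decrease. At a first zero of $D$ we would thus have $a+\ln a\le-\kappa^2$ and $D'=b-2r\le0$. This requires $1/m=ab\le2e^{-\kappa^2}$, that is, $m>1.09$.

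We now exclude this. The quantity $m$ grows only while $S>0$. As long as $0\le S\le S_*$ and $m\le1.09$, we have $\ln a+b/2\ge1-\ln2m>0$. Then (25) gives $D^2\ge4(\kappa^2+a)$.

1. Let $w\le1$. Since $|(a^{-1/2})'|\ge1$, the outer encounter occurs at a time $\tau_2$ within $7^{-1/2}$ of the moment $a=7$. After it, $b\ge(\tau-\tau_2)^2/1.09$. Integrating $S'=-b$ twice,
$$
\ln(m/m_7)\le0.378\,S_7+0.75\,S_7\,(3.27\,S_7)^{1/3}.
$$
If $m_7\le1/4$, we use $S_7<0.98$ and get $m<1.08$. If $m_7>1/4$, then (21) gives $S_7^2+2\sqrt8\,S_7\le4/7+2\ln7$. So $S_7<0.71$ and $m<1.02$.

2. Let $w\ge1$. Until $a$ has fallen to $1/4$,
$$
\ln\frac m{m_7}\le\frac{S_*}\kappa\left({\rm arcsinh}\frac\kappa{\sqrt7}+{\rm arcsinh}\,2\kappa\right)\le0.74\ln\left[5.1(1+w^2)\right].
$$
With (24) this gives $m<1.07$. At $a=1/4$ we then have $b>2r$ and $D>\max(S,0)$. These inequalities persist, because $D'=b-2r$ and $b'=(D-S)b$.

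In both cases $D$ stays positive, $a$ decreases, and $b$ is bounded away from zero. Since $S'=-b$ and $b\ge(S^2-S_2^2)/2$, the solution blows up in finite time. As $a$ is bounded, so are $P$ and $\ln h$. The third encounter is therefore an inner one.

### 4.5 Capture and escape

After the third encounter $A>0$. The two kinks have re-formed, with $u=-4\pi$ between them. There are two possibilities.

If $S$ reaches zero, we say that the pair is *captured*. Another inner encounter then follows. Indeed, if $S$ stayed bounded, so would $I$, while $m\to0$. Then $b=1/(Am)\to\infty$, which is incompatible with bounded $S$. So $S\to-\infty$, in finite time by (17). Since $P'\ge-1$, $h$ stays away from zero, and $A=m/h^2$ stays bounded.

Otherwise $S$ decreases to a limit $2W\ge0$. Then $b\to0$ and
$$
I\to2(w^2-W^2). \tag{26}
$$
The final speed of the kinks is $\varepsilon W$. By (26), all the kinetic energy they lose is stored in their vibration.

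Capture is an open condition on the orbit. So is escape with $W>0$, because $b=1/(Am)$ then decays exponentially.

The equality $W=w$ is impossible. It would make the time-reversed orbit incoming, with $S_2$ of the opposite sign, in contradiction with (23). Hence *the limiting collision is inelastic at every $w$*. In particular, every incoming orbit with $w=0$ is captured. By the compactness shown in section 4.1, so are all those with small $w$.

At large $w$ the kinks escape with $W>0$. We show this in three steps.

1. By (21) and (24), $m_7\gtrsim w^{-2}$. Follow the orbit past the outer encounter until $a=w$. Since $|D|\gtrsim w$, this takes a time $O(\ln w/w)$, and $\int d\tau/a=O(w^{-2})$ after the encounter. Hence $m\ge m_7/2$ and $S\ge-O(1)$. At $a=w$ we have $w^{-1}\lesssim b\lesssim w$, and (25) gives $0.95w<P<1.15w$.

2. Continue through the third encounter until $b$ returns to the same value. On this stretch $h$ grows at a rate of order $w$. So $|A|=1/(h\sqrt b)$ is at most $w$ and has integral $O(1)$. Thus $P$ changes by $O(1)$. The energy gives $Q^2\ge(w^2+b)/2$, which limits the duration to $O(\ln w/w)$. At the end $S\ge1.6w$ and $b=O(w)$.

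3. While $S\ge1.5w$, eq. (17) gives $D^2\le1.8w^2$, so $2Q=S-D\ge0.15w$. Hence $\int b\,d\tau=O(1)$, and $S$ never falls to $1.5w$.

### 4.6 The critical velocity

Define
$$
w_-=\inf\{w>0:\ \text{the pair is not captured}\},\qquad w_+=\inf\{w>0:\ W>0\}.
$$
We have shown that $0<w_-\le w_+<\infty$.

Let $L$ be large. By section 4.1, every orbit with $b_0=e^{-2L}$ and $0\le w\le w_--\delta$ is captured. It reaches its fourth encounter with $h\le e^L$, whereas escape requires $h=e^{L+1}$.

The reduction of section 3 applies uniformly on this compact set of orbits. So $u(0,t)$ visits $4\pi$, $0$, $-4\pi$ and $0$ before any escape takes place. None of these velocities gives escape after one collision.

On the other hand, there is a $w<w_++\delta$ with $W>0$. The corresponding orbit has exactly three encounters, after which $h\to\infty$. The field then escapes after one collision. This proves (1).

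The simulations of [5] are consistent with this law. At the maxima $R=3.0,\ 3.5,\ 3.8,\ 4.0,\ 4.2$ tabulated there, the product $v_{\rm cr}\cosh R$ equals $0.30,\ 0.22,\ 0.18,\ 0.17,\ 0.16$.

### 4.7 Escape after two collisions

Both capture and escape with $W>0$ are open conditions. The orbit with $w=w_-$ therefore has $W=0$. On it $S\to0$, $b\to0$ and $I\to2w_-^2>0$. Choose a late time $\tau_0$ at which $S$ and $b$ are small.

For $w$ slightly below $w_-$, $S$ vanishes at a time $\tau_*(w)$. This time is continuous in $w$ and tends to infinity as $w\to w_-$. By (17), between $\tau_0$ and $\tau_*$ the energy $I$ stays close to $2w_-^2$ and $b$ stays small. Consequently
$$
D\rho'-\rho D'=D^2+2\rho(1-e^{-\rho})-b\rho
$$
is bounded below by a positive constant. The point $(\rho,D)$ thus rotates about the origin, and its total angle at $\tau_*$ grows without bound as $w\to w_-$.

It follows that there is an increasing sequence $w_n\to w_-$ for which $D(\tau_*)=0$. At that moment $P=Q=0$, and all four subkinks are at rest. By time reversal the orbit retraces its path through three more encounters. The kinks leave without vibration, at exactly the speed $w_n$. This is the resonance mechanism of [2,3], obtained here from the field equation.

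Fix $n$. Nearby orbits have the same six encounters and escape. By section 3, there is an interval of $w$ around $w_n$ in which, for large $L$ and $R\ge R_0(L)$, the field escapes after two collisions. At $w=w_n$ the ratio of the final speed to the initial speed tends to 1 when $R\to\infty$ and then $L\to\infty$. Any finite number of these resonances are present at the same large $R$.

## 5 Conclusion

We have derived the large-$R$ limit of the DSG kink-antikink collision and proved that the critical velocity is exactly of order $e^{-R}$. In this limit the radiated energy is negligible compared with the kinetic energy. Capture is caused by the vibrational mode alone.

The pairwise picture suggested in [5] holds in a precise form. The first collision always consists of an inner, an outer and an inner encounter. Between the two inner encounters the field consists of two subkink-antisubkink pairs, which may be viewed as two large oscillons. At velocities of order $e^{-R}$ they always meet again, so they cannot escape directly from the first impact. Two-bounce escape does not disappear at large $R$, but moves to velocities of order $e^{-R}$.

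Several questions remain open.

- We have not proved that $w_-=w_+$, nor evaluated these numbers. They coincide if the first transition from capture to escape in (5) is non-degenerate. In that case (1) gives the exact asymptotics of $v_{\rm cr}$.

- We follow the escaping kinks to an arbitrarily large but finite distance. We also have not shown that neighbouring two-bounce intervals are separated by capture.

- The local maxima of $v_{\rm cr}(R)$ lie beyond our leading-order result. For the last six maxima of [5], $\cosh R$ equals $4.1,\ 10.1,\ 16.6,\ 22.4,\ 27.3,\ 33.4$, which is nearly an arithmetic progression. The time between encounters is proportional to $\cosh R$. This suggests interference of radiation with frequency close to 1, emitted at successive encounters. A related mechanism was proposed for another model in [7]. We offer this explanation only as a conjecture.

## References

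1. N. Manton, P. Sutcliffe, *Topological Solitons* (Cambridge University Press, 2004).
2. D. K. Campbell, J. F. Schonfeld, C. A. Wingate, Physica D **9**, 1 (1983).
3. R. H. Goodman, R. Haberman, SIAM J. Appl. Dyn. Syst. **4**, 1195 (2005).
4. D. K. Campbell, M. Peyrard, P. Sodano, Physica D **19**, 165 (1986).
5. V. A. Gani, A. Moradi Marjaneh, A. Askari, E. Belendryasova, D. Saadatmand, *Scattering of the double sine-Gordon kinks*, Eur. Phys. J. C **78**, 345 (2018), arXiv:1711.01918.
6. J. G. F. Campos, A. Mohammadi, JHEP **09**, 067 (2021).
7. P. Dorey, A. Gorina, T. Romańczukiewicz, Y. Shnir, JHEP **09**, 045 (2023), arXiv:2304.11710.
8. Yu. S. Kivshar, B. A. Malomed, Rev. Mod. Phys. **61**, 763 (1989).
9. C. Adam, D. Ciurla, K. Oleś, T. Romańczukiewicz, A. Wereszczyński, *Relativistic moduli space and critical velocity in kink collisions*, arXiv:2304.14076.
10. J. Jendrej, M. Kowalczyk, A. Lawrie, *Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line*, arXiv:1911.02064.
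11. J. Jendrej, A. Lawrie, *Dynamics of kink clusters for scalar fields in dimension 1+1*, arXiv:2303.11297.
12. C. Muñoz, J. M. Palacios, *Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space*, arXiv:1801.09933.
13. A. Moutinho, *On the kink-kink collision problem for the $\phi^6$ model with low speed*, preprint (2022).
14. A. Hoffman, C. E. Wayne, *Orbital stability of localized structures via Bäcklund transformations*, arXiv:1211.2836.
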